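\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{propconstr}[subsubsection]{Proposition-Construction}
\newtheorem{facts}[subsubsection]{Fact}
\newtheorem{goal}[subsubsection]{Goal}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{notn}[subsubsection]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand\nc{\newcommand}
\nc\on{\operatorname}
\nc\ssec{\subsection}
\nc\sssec{\subsubsection}
\nc\Bun{\on{Bun}}
\nc\Dmod{\on{D}}
\nc\QCoh{\on{QCoh}}
\nc\Exp{\on{Exp}}
\nc\Ad{\on{Ad}}
\nc\Lie{\on{Lie}}
\nc\Sym{\on{Sym}}
\nc\Nor{\on{Nor}}
\nc\RHom{\on{RHom}}
\nc\PsId{\on{Ps-Id}}
\nc\ind{\mathbf{ind}}
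\nc\Gm{{\mathbb G_m}}
\nc\BB{{\mathbb B}}
\nc\dg{{\dot\gamma}}
\nc\wt{\widetilde}
\nc\ol{\overline}
\nc\cA{{\mathcal A}}\nc\cB{{\mathcal B}}\nc\cC{{\mathcal C}}
\nc\cD{{\mathcal D}}\nc\cE{{\mathcal E}}\nc\cF{{\mathcal F}}
\nc\cG{{\mathcal G}}\nc\cH{{\mathcal H}}\nc\cK{{\mathcal K}}
\nc\cL{{\mathcal L}}\nc\cM{{\mathcal M}}\nc\cN{{\mathcal N}}
\nc\cO{{\mathcal O}}\nc\cP{{\mathcal P}}
\nc\fg{{\mathfrak g}}\nc\fk{{\mathfrak k}}\nc\fm{{\mathfrak m}}
\nc\fp{{\mathfrak p}}\nc\ft{{\mathfrak t}}\nc\fu{{\mathfrak u}}

\begin{document}

\title[Dualizability with level structure]{Dualizability on the moduli stack of bundles with level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a non-abelian reductive group and $X$ a smooth projective curve of genus $g$ in characteristic $0$. We prove that the DG-category of D-modules on the moduli of $G$-torsors on $X$ with full level structure at a point is not dualizable, and in particular not compactly generated. The same holds at every principal level $N\neq0$ with $2g-2+\deg N>0$. This answers questions of Drinfeld--Gaitsgory and of Gaitsgory. For $G$ semisimple and $g\ge2$ we settle the problem for every level subgroup equipped with a character, tame or wild: the category is dualizable if and only if it is compactly generated, if and only if the level has finitely many exponents. When the character is zero, these levels are exactly the parahoric ones.
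\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\ssec{Motivation: duality in the presence of ramification}

Let $G$ be a connected reductive group and $X$ a connected smooth projective curve of genus $g$, over an algebraically closed field $k$ of characteristic $0$. The unramified automorphic category $\Dmod(\Bun_G)$ has a well developed duality theory. This paper determines when the first ingredient of that theory, the dual category, survives the introduction of level structure.

\sssec{Work of \cite{DG15}, \cite{Gai17} and \cite{Che}}
Drinfeld and Gaitsgory \cite{DG15} proved that $\Dmod(\Bun_G)$ is compactly generated, although $\Bun_G$ is not quasi-compact. It is therefore dualizable, and there are two pseudo-identity functors
$$\PsId_{\on{naive}},\ \PsId_!:\Dmod(\Bun_G)^\vee\to\Dmod(\Bun_G).$$
Gaitsgory \cite{Gai17} proved that $\PsId_!$ is an equivalence, called the miraculous duality. Chen \cite{Che} proved the Deligne--Lusztig duality. It expresses $\PsId_{\on{naive}}\circ\PsId_!^{-1}$ through the enhanced Eisenstein series and constant term functors of all standard parabolics.

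\sssec{Work of \cite{DW} and \cite{Wan}}
Chen's theorem categorifies an inversion formula of Drinfeld and Wang for an operator on automorphic functions. Their formula holds at every level, whereas the categorical theorem accounts for its unramified part. To go further one needs the dual of $\Dmod(\Bun_G^N)$, where $\Bun_G^N$ classifies $G$-torsors trivialized along an effective divisor $N$.

\sssec{The question, and the work of \cite{Nam}}
In the introduction to \cite{DG15}, Drinfeld and Gaitsgory predicted compact generation for parabolic structures. They left open all deeper levels, starting with a reduction to the unipotent radical of a Borel subgroup at one point, and made no prediction for them. Gaitsgory's Bourbaki report \cite[\S1.2.3]{Gai16} names this problem as an obstacle to the ramified geometric Langlands program. In \cite[\S3]{Gai25}, both compact generation and dualizability at full level are recorded as unknown. Nam \cite{Nam} proved compact generation for Iwahori level at finitely many points.

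\sssec{The current work}
We show that the answer is negative for principal levels. In particular $\Dmod(\Bun_G^N)$ has no self-duality of any kind. It is also not equivalent to the ind-completion of any small category, such as a category of coherent sheaves on a stack of local systems. We then find the exact condition on a level structure under which compact generation holds. Many wildly ramified levels satisfy it.

\ssec{Level structures and their exponents}\label{ssec-level}

For an affine algebraic group $H$, let $H_N$ be the algebraic group of maps $N\to H$, and let $\mathfrak h_N$ be its Lie algebra. Constant maps give a homomorphism $H\to H_N$.

\begin{defn}
A \emph{level} consists of an effective divisor $N$, a closed subgroup $K\subset G_N$, and a $K$-invariant linear form $\psi$ on $\fk=\Lie K$. We put $\Bun_G^K:=\Bun_G^N/K$. We write $\Dmod_\psi(\Bun_G^K)$ for the DG-category of $(K,\psi)$-equivariant D-modules on $\Bun_G^N$.
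\end{defn}

The map $\Bun_G^K\to\Bun_G$ is a fibration with fiber $F:=G_N/K$. A point $f\in F$ has a stabilizer $K_f$, and $\psi$ gives by conjugation a character $\psi_f$ of $\fk_f=\Lie K_f$.

For a cocharacter $\gamma:\Gm\to G$, let $\fu\subset\fg$ be the sum of its positive weight spaces. Put $\dg:=d\gamma(1)$, and regard it also as an element of $\fg_N$.

\begin{defn}
The set of \emph{exponents} of the level in the direction $\gamma$ is
$$\Exp_\gamma:=\{\langle\xi,\dg\rangle\;:\;\xi\in\fg_N^*,\ \ \xi|_{\fu_N}=0,\ \ \xi|_{\fk_f}=\psi_f\text{ for some }f\in F\}\subset k.$$
The level \emph{has finitely many exponents} if $\Exp_\gamma$ is finite for every $\gamma$.
\end{defn}

\begin{rem}
An invariant form on $\fg$ identifies $\fg_N^*$ with the space of polar parts along $N$ of $\fg$-valued $1$-forms. The definition considers those polar parts that are allowed by the level and lie in the parabolic subalgebra defined by $\gamma$. It records the sum of their residues in the direction $\gamma$.
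\end{rem}

\begin{exam}\label{exam-wild}
Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup. Take $K=B_N$, and let $\psi\in\ft_N^*$ have regular leading coefficient at each point of $N$. The poles may have any order. This level has finitely many exponents, see \S\ref{sssec-wild}.
\end{exam}

The following result is proved in Appendix \ref{app-exp}.

\begin{prop}\label{prop-parahoric}
Let $G$ be semisimple and $\psi=0$. The level has finitely many exponents if and only if $K$ is a parabolic subgroup of $G_N$, that is, if and only if the level is parahoric at each point of $N$.
\end{prop}

\ssec{The main theorems}

\begin{thm}\label{thm-principal}
Let $G$ be reductive and non-abelian, and let $N\ne0$ satisfy $2g-2+\deg N>0$. Then $\Dmod(\Bun_G^N)$ is not dualizable. In particular it is not compactly generated.
\end{thm}

\begin{thm}\label{thm-main}
Let $G$ be semisimple and $g\ge2$. For any level $(N,K,\psi)$ the following are equivalent:
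\begin{itemize}
\item[(1)] $\Dmod_\psi(\Bun_G^K)$ is compactly generated;
\item[(2)] $\Dmod_\psi(\Bun_G^K)$ is dualizable;
\item[(3)] the level has finitely many exponents.
\end{itemize}
The implication $(3)\Rightarrow(1)$ holds in every genus.
\end{thm}

Together with Proposition \ref{prop-parahoric}, this gives:

\begin{cor}\label{cor-parahoric}
Let $G$ be semisimple and $g\ge2$. If $K$ is parabolic in $G_N$, then $\Dmod(\Bun_G^K)$ is compactly generated. For every other $K$ it is not dualizable.
\end{cor}

For a non-empty finite set $\underline x\subset X$, the category at full level is $\on{colim}_n\Dmod(\Bun_G^{n\underline x})$, where the colimit is taken along pullbacks.

\begin{cor}\label{cor-full}
For every curve $X$ and every non-abelian reductive $G$, the category at full level is not dualizable.
\end{cor}

\proof
For $n\ge1$ the map $\Bun_G^{(n+1)\underline x}\to\Bun_G^{n\underline x}$ is a torsor under a vector group. So the transition functors are fully faithful and have continuous right adjoints. Hence $\Dmod(\Bun_G^{3\underline x})$ is a retract of the colimit. A retract of a dualizable category is dualizable, and Theorem \ref{thm-principal} applies to $N=3\underline x$.

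\qed[Corollary \ref{cor-full}]

\begin{rem}
Take $N=x+y$ with $x\neq y$, and let $K$ be the diagonal of $G\times G$. Then $\Bun_G^K$ is the stack of $G$-torsors on the nodal curve obtained by identifying $x$ and $y$. By Corollary \ref{cor-parahoric}, its category of D-modules is not dualizable if $g\ge2$ and $G\ne1$ is semisimple.
\end{rem}

\begin{rem}
The results have the following limits.
\begin{itemize}
\item The implication $(2)\Rightarrow(3)$ needs a hypothesis on the genus. Let $X=\mathbb P^1$, let $N$ be a point, and let $K$ be the unipotent radical of $B$. Each quasi-compact open of $\Bun_G^K$ then has finitely many points. So $!$-extensions are always defined, and the category is compactly generated. We do not classify all levels for $g\le1$.
\item For levels with finitely many exponents we obtain the dual category. We do not prove a miraculous or a Deligne--Lusztig duality for them.
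\item The ind-holonomic subcategory is always compactly generated \cite[Appendix A]{Che}. Our negative results thus do not bear on the $\ell$-adic conjectures of \cite{Gai25}.
\end{itemize}
\end{rem}

\sssec{Relation with earlier arguments}
The closest negative result is in \cite[\S12]{DG15}, where compact generation is shown to fail for certain smooth non-quasi-compact \emph{schemes}. Near infinity, the points of our stacks have automorphism groups of unbounded dimension, and in the unramified case it is the automorphisms that force compact generation. Our main task is to produce, in spite of them, enough invariant distributions supported near infinity. We do so with a formal version of the classical stationary phase expansion and a count of Gelfand--Kirillov dimensions.

Several ideas are borrowed. The use of compact morphisms to test dualizability comes from \cite{Lur} and \cite{Efi}. The charts given by the opposite parabolic, and the strategy for proving compact generation, come from \cite{DG15}. The ``very good'' property is due to Beilinson and Drinfeld \cite{BD}. Lemma \ref{lem-weights}, which replaces the contraction principle of \cite{DG15}, is in the spirit of the Casselman--Osborne lemma \cite{CO}.

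\ssec{Organization of this paper}
In \S\ref{sec-outline} we reduce both theorems to four steps, which are carried out in \S\S\ref{sec-1}--\ref{sec-4}. Appendix \ref{app-exp} contains the group theory of exponents. Appendix \ref{app-good} contains a dimension estimate.

\ssec{Notations and conventions}

\begin{notn}[Categories and stacks]
DG-categories are cocomplete and $k$-linear. Dualizability refers to the Lurie tensor product, and compactly generated categories are dualizable. Algebraic stacks are locally of finite type over $k$, have affine diagonal, and are countable unions of quasi-compact opens.
\end{notn}

\begin{notn}[D-modules]\label{notn-D}
The character $\psi$ defines a twisting on $\BB K$, hence on every stack $Y$ over $\BB K$. We write $\Dmod_\psi(Y)$ for the category of twisted D-modules. For smooth $Y$ we view its objects as left D-modules. The symbols $\Gamma$ and $H^0$ always refer to the underlying quasi-coherent complex. We use the following standard facts for smooth stacks; see \cite{DG13}, \cite{DG15}, and \cite{GR} for twistings.
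\begin{itemize}
\item[(D1)] The forgetful functor $\Dmod_\psi(Y)\to\QCoh(Y)$ is continuous and conservative. It has a left adjoint $\ind$, which commutes with restriction to opens.
\item[(D2)] If $Y$ is quasi-compact, then $\Gamma(Y,-)$ is continuous, and the perfect complexes are compact generators of $\QCoh(Y)$ \cite[Theorems 1.4.2 and 3.3.5]{DG13}. Hence $\Dmod_\psi(Y)$ is compactly generated.
\item[(D3)] Let $i$ be a closed embedding of smooth stacks with normal bundle $\Nor$. Then $i_*$ is an equivalence onto the objects supported on the image. The quasi-coherent complex underlying $i_*\cN$ has a functorial exhaustive filtration with graded pieces $\Sym^n\Nor\otimes\det\Nor\otimes\,\cN$, $n\ge0$.
\item[(D4)] Pullback along a gerbe for a smooth unipotent group scheme is an equivalence on twisted D-modules.
\item[(D5)] A ring of twisted differential operators on a connected smooth affine variety is simple and finitely generated. The Gelfand--Kirillov dimension of a finitely generated module equals the dimension of its characteristic variety \cite{MS}.
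\end{itemize}
\end{notn}

\begin{notn}[Reductive groups]
We fix a non-degenerate invariant form on $\fg$. A cocharacter $\gamma$ gives a grading $\fg=\bigoplus\fg_j$ and opposite parabolics $P=MU$ and $P^-=MU^-$, with $\fm=\fg_0$ and $\fu=\fg_{>0}$. The group $Q:=\Gm\ltimes U_N$ acts on $F$, with $\Gm$ acting through $\gamma$. We will use that $\dg+\fu_N$ is a single $U_N$-orbit. For a torsor $E$ and a representation $V$ of its structure group, $V_E$ is the associated vector bundle.
\end{notn}

\section{Outline of the proof}\label{sec-outline}

Steps 1--3 prove Theorem \ref{thm-principal} and the implication $(2)\Rightarrow(3)$ of Theorem \ref{thm-main} together. In those steps we are in one of two cases, and we define a divisor $N_0$ accordingly.
\begin{itemize}
\item[(I)] $G$ is non-abelian reductive, $K$ is trivial, $N\neq0$ and $2g-2+\deg N>0$. We put $N_0:=N$.
\item[(II)] $G$ is semisimple, $g\ge2$, and some set $\Exp_\gamma$ is infinite. We put $N_0:=0$.
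\end{itemize}
Let $Y^0\subset\Bun_G^K$ be the preimage of the neutral component $\Bun_G^0$ of $\Bun_G$. Since $\Dmod_\psi(Y^0)$ is a direct factor of $\Dmod_\psi(\Bun_G^K)$, it is enough to reach the following goal.

\begin{goal}\label{goal-neg}
In both cases, $\Dmod_\psi(Y^0)$ is not dualizable.
\end{goal}

\ssec{Step 1: a uniform bound forced by dualizability}

The following is proved in \S\ref{sec-1}. Its point is that $r$ does not depend on $\cB$ or $s$.

\begin{prop}\label{prop-bound}
Let $Y$ be a smooth stack over $\BB K$. Let $\theta$ be a section of a line bundle $\cL$ on $Y$ whose non-vanishing locus is quasi-compact. Suppose that $\Dmod_\psi(Y)$ is dualizable. Then there is a quasi-compact open $V_0\subset Y$ with the following property. For each quasi-compact open $V\subset Y$ there is an integer $r\geq0$ such that
$$\theta^rs|_V=0\quad\text{for all }\cB\in\Dmod_\psi(Y)\text{ with }\cB|_{V_0}=0\text{ and all }s\in H^0(Y,\cB).$$
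\end{prop}

\sssec{The theta function}\label{sssec-theta}
Choose a line bundle $\cF$ of degree $g-1$ on $X$ without cohomology. The complex $\Gamma(X,\fg_E\otimes\cF)$ has Euler characteristic $0$. Its inverse determinant is therefore a line bundle $\cL$ on $\Bun_G^0$ with a canonical section $\theta$, which is non-zero exactly where the complex is acyclic. At such points $\fg_E$, and hence $E$, is semistable. So the non-vanishing locus is quasi-compact. It contains the trivial torsor, so it is dense in the irreducible stack $\Bun_G^0$. We use the same symbols for the pullbacks of $\cL$ and $\theta$ to $Y^0$.

\ssec{Step 2: violating the bound by stationary phase}

Following \cite{BD}, a smooth stack is \emph{very good} if, for each $n>0$, the points whose automorphism group has dimension $\ge n$ form a locus of codimension $>n$. Appendix \ref{app-good} shows:

\begin{lem}\label{lem-good}
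In both cases, $Y^0$ is very good.
\end{lem}

Let $Y$ be a smooth stack over $\BB K$ and let $p:W\to Y$ be a smooth map from a connected affine variety. A function $S$ on $W$ has a relative differential $\sigma:=d_{W/Y}S$. For a twisted D-module $\cN$ on $W$, the graded space
$$\cK^\bullet:=H^0(W,\Omega^\bullet_{W/Y}\otimes\cN)$$
carries two anticommuting differentials: the relative de Rham differential $\nabla$, and $\sigma\wedge$.

\begin{defn}\label{defn-chart}
An \emph{oscillating chart} of $Y$ consists of $(p,S,\cN)$ as above and a closed subvariety $W_\infty\subset W$, subject to three conditions.
\begin{itemize}
\item[(a)] The section $\sigma$ is transversal to the zero section of $\Omega^1_{W/Y}$, and its zero locus $C$ is connected.
\item[(b)] The module $\cN$ is non-zero and is supported on $C$.
\item[(c)] Each element of $\cK^0$ lies in a graded subspace $\cK_1^\bullet\subset\cK^\bullet$, stable under $\nabla$ and $\sigma\wedge$, such that $H^1(\cK_1^\bullet,\sigma\wedge)=0$ and $\cK_1^0$ is killed by a single power of the ideal of $W_\infty$.
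\end{itemize}
\end{defn}

In \S\ref{sec-2} we prove:

\begin{prop}\label{prop-phase}
Let $Y$ be very good and equipped with an oscillating chart. Let $\theta$ be a section of a line bundle on $Y$ with $p^*\theta\ne0$, and let $r\ge0$. Then there are $\cB\in\Dmod_\psi(Y)$ and $s\in H^0(Y,\cB)$ such that $\cB$ vanishes on every open disjoint from $p(W_\infty)$, and $\theta^rs|_{p(W)}\ne0$.
\end{prop}

\ssec{Step 3: oscillating charts near infinity}

The following construction occupies \S\ref{sec-3}.

\begin{propconstr}\label{prop-charts}
In both cases, for every quasi-compact open $V_0\subset Y^0$ there is an oscillating chart of $Y^0$ with $p(W_\infty)\cap V_0=\emptyset$.
\end{propconstr}

\sssec{Deduction of Goal \ref{goal-neg}}
Suppose that $\Dmod_\psi(Y^0)$ is dualizable, and take $\theta$ from \S\ref{sssec-theta}. Proposition \ref{prop-bound} gives an open $V_0$. Choose a chart for $V_0$ by Proposition-Construction \ref{prop-charts}, and let $r$ be the integer attached to the quasi-compact open $V=p(W)$. The map $W\to\Bun_G^0$ has open image, so $p^*\theta\neq0$. Lemma \ref{lem-good} and Proposition \ref{prop-phase} give a pair $(\cB,s)$ with $\cB|_{V_0}=0$ and $\theta^rs|_V\ne0$. This contradicts the choice of $r$.

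\qed[Goal \ref{goal-neg} and Theorem \ref{thm-principal}]

\ssec{Step 4: compact generation}

It remains to prove $(3)\Rightarrow(1)$. Here $G$ is semisimple and $g$ is arbitrary. We use the coarsened Harder--Narasimhan stratification of \cite[\S7 and Appendix B]{DG15} in the following form.

\begin{facts}\label{fact-strata}
Let $c\ge\max(0,2g-2)$. There is an exhaustion $V_0\subset V_1\subset\cdots$ of $\Bun_G$ by quasi-compact opens such that each reduced closed substack $\mathcal Z=V_n-V_{n-1}$ of $V_n$ is described as follows. There are a proper parabolic $P=MU$ and a quasi-compact open $\mathcal Z_M\subset\Bun_M$ such that:
\begin{itemize}
\item the Harder--Narasimhan coweight of each point of $\mathcal Z_M$ takes values $>c$ on the roots of $U$;
\item the stack $\Bun_P\times_{\Bun_M}\mathcal Z_M$ maps isomorphically\footnote{The map is finite and bijective on field-valued points by reduction theory. It is unramified because of the second vanishing in (\ref{eqn-vanish}).} onto $\mathcal Z$.
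\end{itemize}
\end{facts}

We take $c=\max(0,2g-2)+\deg N$. In characteristic $0$, the Harder--Narasimhan slopes of $\fu_E$ are the values just mentioned. Hence
\begin{equation}\label{eqn-vanish}
H^1(X,\fu_E(-N))=0,\qquad H^0(X,\fu^-_E)=0\qquad\text{for }E\in\mathcal Z_M.
\end{equation}
A superscript $K$ will denote preimages in $\Bun_G^K$. In \S\ref{sec-4} we prove:

\begin{prop}\label{prop-trunc}
If the level has finitely many exponents, then $i_*:\Dmod_\psi(\mathcal Z^K)\to\Dmod_\psi(V_n^K)$ has a left adjoint $i^*$.
\end{prop}

Let $j:V_{n-1}^K\to V_n^K$ be the complementary open embedding. By the proposition, $j^*$ has the left adjoint $j_!=\on{Fib}(j_*\to i_*i^*j_*)$, and $j_!$ preserves compact objects. Therefore $\Dmod_\psi(\Bun_G^K)=\lim_n\Dmod_\psi(V_n^K)$ is also the colimit of these categories along the functors $j_!$. By (D2) it is compactly generated; see \cite[Proposition 1.7.5 and Corollary 1.9.4]{DG15}.

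\qed[Theorem \ref{thm-main}]

\section{Step 1}\label{sec-1}

This section proves Proposition \ref{prop-bound}. The argument is formal.

\ssec{A compact morphism}
Put $\cA:=\ind(\cO_Y)$. Morphisms $\cA\to\cB$ are the same as elements of $H^0(Y,\cB)$. Let $1\in H^0(Y,\cA)$ correspond to the identity.

A dualizable category is a retract of a compactly generated one \cite[Proposition D.7.3.1]{Lur}. So there are continuous functors $a:\Dmod_\psi(Y)\to\cC$ and $b:\cC\to\Dmod_\psi(Y)$ with $b\circ a\simeq\on{Id}$ and $\cC$ compactly generated. Write $a(\cA)$ as a filtered colimit of compact objects $c_\alpha$. Then $\cA=\on{colim}b(c_\alpha)$.

Let $V_\theta$ be the non-vanishing locus of $\theta$. By (D2), the section $1|_{V_\theta}$ comes from $H^0(V_\theta,b(c_\alpha))$ for some $\alpha$. Fix such an $\alpha$, put $\cM:=b(c_\alpha)$, and let $u:\cM\to\cA$ be the structure map.

\begin{lem}\label{lem-V0}
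There is a quasi-compact open $V_0$ such that $s\circ u=0$ for every morphism $s:\cA\to\cB$ with $\cB|_{V_0}=0$.
\end{lem}

\proof
Let $Y_1\subset Y_2\subset\cdots$ be an exhaustion by quasi-compact opens. If the lemma fails, there are morphisms $s_n:\cA\to\cB_n$ with $\cB_n|_{Y_n}=0$ and $s_n\circ u\ne0$. On each $Y_m$ almost all the $\cB_n$ vanish. Hence $\bigoplus\cB_n$ is also the product of the $\cB_n$ in $\Dmod_\psi(Y)=\lim_m\Dmod_\psi(Y_m)$, and the $s_n$ define a morphism $\cA\to\bigoplus\cB_n$. Since $c_\alpha$ is compact, the composition
$$c_\alpha\to a(\cA)\to\bigoplus a(\cB_n)$$
factors through a finite subsum. Applying $b$, we get $s_n\circ u=0$ for large $n$, a contradiction.

\qed[Lemma \ref{lem-V0}]

\ssec{Proof of Proposition \ref{prop-bound}}
We may enlarge $V$ so that it contains $V_\theta$. By (D2), for every $\cF\in\QCoh(V)$ we have
$$H^0(V_\theta,\cF)=\on{colim}_r H^0(V,\cL^r\otimes\cF),$$
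with transition maps given by $\theta$. Apply this to $\cM$ and to $\cA$. We find an integer $r$ and an element $m\in H^0(V,\cL^r\otimes\cM)$ with $u(m)=\theta^r\cdot1|_V$. For any $(\cB,s)$ as in the proposition, Lemma \ref{lem-V0} now gives $\theta^rs|_V=(s\circ u)(m)=0$.

\qed[Proposition \ref{prop-bound}]

\section{Step 2}\label{sec-2}

This section proves Proposition \ref{prop-phase}. We construct sections $e^{S/\hbar}(s_0+\hbar s_1+\cdots)$ that are constant along the fibers of $p$. We then show that there are too many of them for a fixed power of $\theta$ to kill them all.

\ssec{Two consequences of Kashiwara's lemma}

\begin{lem}\label{lem-kash}
Let $\cD$ be a ring of twisted differential operators on a smooth affine variety. Let $\sigma$ be a transversal section of a vector bundle $\Omega$, with connected zero locus $C$ defined by the ideal $I$. Let $\cN$ be a $\cD$-module supported on $C$, and let $\cN^I$ be the subspace killed by $I$.
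\begin{itemize}
\item[(1)] The complex $(\Lambda^\bullet\Omega\otimes\cN,\sigma\wedge)$ has cohomology $\cN^I$ in degree $0$ and none in other degrees.
\item[(2)] If $\cN\ne0$, then the annihilator of $\cN^I$ in $\cD$ is $\cD I$.
\end{itemize}
\end{lem}

\proof
The quotient $\cD/\cD I$ is a right module over a ring $\cD_C$ of twisted differential operators on $C$. It is projective, because it has a filtration with graded pieces $\Sym^n\Nor\otimes\,\cD_C$. By Kashiwara's lemma, the action map
$$(\cD/\cD I)\otimes_{\cD_C}\cN^I\to\cN$$
is an isomorphism.

Locally the components $x_1,\dots,x_m$ of $\sigma$ are part of a coordinate system. Then $\cN=k[\partial_1,\dots,\partial_m]\otimes\cN^I$, and $-x_i$ acts by differentiation in the variable $\partial_i$. So (1) is the Poincar\'e lemma for polynomials.

For (2), let $A\in\cD$ have non-zero image in $\cD/\cD I$. By projectivity there is a right $\cD_C$-linear map $\lambda:\cD/\cD I\to\cD_C$ with $\lambda(A)\ne0$. The ring $\cD_C$ is simple, so it acts faithfully on $\cN^I\neq 0$. Choose $s_0\in\cN^I$ with $\lambda(A)s_0\ne0$. Then $A\otimes s_0\ne0$, and hence $As_0\neq0$.

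\qed[Lemma \ref{lem-kash}]

\ssec{Proof of Proposition \ref{prop-phase}}
Let $d=\dim W$, and let $m$ be the relative dimension of $p$. Let $\cD$ be the ring of twisted differential operators on $W$. Let $I$ and $I_\infty$ be the ideals of $C$ and $W_\infty$. The twisting is pulled back from $Y$, so the sections of $T_{W/Y}$ map canonically to $\cD$. They act on $\cN$ through $\nabla$.

\sssec{The module $\cB$}
The algebra $\cD_\hbar:=\cD\otimes k(\hbar)$ acts on $\cN(\!(\hbar)\!)$. It has the automorphism $\tau=\exp(-\hbar^{-1}\on{ad}S)$, which fixes functions and sends a first order operator $\xi$ to $\xi+\hbar^{-1}[\xi,S]$.

Let $\wt\cN\subset\cN(\!(\hbar)\!)$ consist of the series killed by some power of $I_\infty$. This is a $\cD_\hbar$-submodule. We let $\cD$ act on it through $\tau$. This makes $\wt\cN$ a twisted D-module on $W$ supported on $W_\infty$, with relative connection $\nabla+\hbar^{-1}\sigma$.

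Let $\cB$ be the sheaf on $Y$ of relatively horizontal sections of $\wt\cN$, with its Gauss--Manin structure of twisted D-module. It vanishes on every open disjoint from $p(W_\infty)$, and
$$H^0(Y,\cB)=\{s\in\wt\cN:(\hbar\nabla+\sigma)s=0\}.$$

\begin{lem}\label{lem-lift}
Every $s_0\in\cN^I$ is the constant term of a series $s=\sum_{j\ge0}\hbar^js_j$ in $H^0(Y,\cB)$.
\end{lem}

\proof
Choose $\cK_1^\bullet$ containing $s_0$ as in Definition \ref{defn-chart}(c). We need elements $s_j\in\cK_1^0$ with $\sigma s_{j}=-\nabla s_{j-1}$, where $s_{-1}=0$. The equation holds for $j=0$. If it holds for $j$, then
$$\sigma\wedge\nabla s_j=-\nabla(\sigma s_j)=\nabla\nabla s_{j-1}=0.$$
As $H^1(\cK_1^\bullet,\sigma\wedge)=0$, we can solve for $s_{j+1}\in\cK_1^0$. One power of $I_\infty$ kills all the $s_j$, so $s\in\wt\cN$.

\qed[Lemma \ref{lem-lift}]

\sssec{The upper bound}
Let $J\subset\cD$ be the left ideal generated by the sections of $T_{W/Y}$ and by the $r$-th power of the ideal of the divisor $\{p^*\theta=0\}$. The characteristic variety of $\cD/J$ is contained in
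$$\{(w,\eta)\in T^*W:\ \theta(p(w))=0,\ \ \eta\text{ kills the image of }T_{W/Y,w}\to T_wW\}.$$
The kernel of $T_{W/Y,w}\to T_wW$ is $\Lie\on{Aut}(p(w))$. Where this kernel has dimension $n$, the covector $\eta$ ranges over a space of dimension $d-m+n$.

The locus where the kernel has dimension $n$ and $p^*\theta$ vanishes has dimension $<d-n$. For $n=0$ this is because $p^*\theta\neq0$ and $W$ is irreducible. For $n>0$ it is because $Y$ is very good. By (D5),
\begin{equation}\label{eqn-upper}
\on{GKdim}(\cD/J)<2d-m.
\end{equation}
Put $J_\hbar:=\tau(J\otimes k(\hbar))$. Gelfand--Kirillov dimension is unchanged by field extensions and by automorphisms of the algebra. So (\ref{eqn-upper}) also holds for $\cD_\hbar/J_\hbar$ over $k(\hbar)$.

\sssec{The lower bound}
Suppose that $\theta^rs|_{p(W)}=0$ for all $s\in H^0(Y,\cB)$. Then $J_\hbar$ kills each such $s\in\cN(\!(\hbar)\!)$.

We claim that if $A_1,\dots,A_l\in\cD$ are linearly independent over $k$ modulo $\cD I$, then they are linearly independent over $k(\hbar)$ modulo $J_\hbar$. Otherwise $\sum c_i(\hbar)A_i\in J_\hbar$ for polynomials $c_i$ that do not all vanish at $0$. Apply this operator to the series of Lemma \ref{lem-lift} and take constant terms. We find that $\sum c_i(0)A_i$ kills $\cN^I$. By Lemma \ref{lem-kash}(2) it lies in $\cD I$. This is a contradiction, and the claim follows.

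Apply the claim inside each power of a finite-dimensional generating subspace of $\cD$. This gives
$$\on{GKdim}_{k(\hbar)}(\cD_\hbar/J_\hbar)\ \ge\ \on{GKdim}(\cD/\cD I).$$
The characteristic variety of $\cD/\cD I$ is $T^*W|_C$, and $C$ is non-empty of codimension $m$. So the right side equals $2d-m$, which contradicts (\ref{eqn-upper}).

\qed[Proposition \ref{prop-phase}]

\section{Step 3}\label{sec-3}

This section proves Proposition-Construction \ref{prop-charts}. The first two subsections are common to the two cases.

We fix a cocharacter $\gamma$ in the coroot lattice such that $P$ is a maximal proper parabolic. In case (I) any such $\gamma$ will do. In case (II) we require $\Exp_\gamma$ to be infinite, which is possible by Lemma \ref{lem-exp}(2). We also fix an integer $h$ such that $\dim H^0(X,\fg_E)\le h$ on $V_0$.

\ssec{The contracting variety}

\sssec{The base}
Apply Lemma \ref{lem-codim} to the group $[M,M]$. We get an $M$-torsor $E_0$ in the neutral component such that $H^0(X,\fm_{E_0}(-N_0))$ is $0$ in case (I) and $k\dg$ in case (II).

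Let $E_1$ be the twist of $E_0$, through the central cocharacter $\gamma$ of $M$, by a line bundle of large degree. Trivialize $E_1$ along $N_0$. The twist does not change $\fm_{E_0}$. The induced $G$-torsor lies in $\Bun_G^0$, since $\gamma$ is in the coroot lattice. For large degree, $E=E_1$ satisfies
\begin{equation}\label{eqn-far}
H^1(X,\fu_E(-N_0))=0,\qquad H^0(X,\fu^-_E)=0,\qquad\dim H^0(X,\fu_E(-N_0))>h.
\end{equation}

By slicing a smooth atlas, we obtain a connected smooth affine variety $Z$ with a point $z_1$ and a map $Z\to\Bun_M^{N_0}$ sending $z_1$ to $E_1$, such that the Kodaira--Spencer map
$$T_zZ\to H^1(X,\fm_E(-N_0))$$
is bijective at $z_1$. The dimension of $H^0(X,\fm_E(-N_0))$ is minimal at $z_1$, so it is constant nearby. After shrinking $Z$, the Kodaira--Spencer map is therefore bijective everywhere, and (\ref{eqn-far}) holds everywhere.

Thus $Z\to\Bun_M^N$ is \'etale in case (I), and $Z\times\BB\Gm\to\Bun_M$ is \'etale in case (II). In case (II) we pass to an \'etale neighborhood of $z_1$ and trivialize the $M$-torsor along $N\times Z$.

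\sssec{The variety $R$}
Put
$$R:=Z\times_{\Bun_M^{N_0}}\Bun_{P^-}^{N_0}.$$
Filter $U^-$ by the weights of $\gamma$. By (\ref{eqn-far}), the map $R\to Z$ is an iterated torsor under the vector bundles with fibers $H^1(X,(\fg_{-j})_E(-N_0))$, $j>0$. So $R$ is a connected smooth affine variety. The inclusion $M\subset P^-$ gives a section $Z\subset R$, with normal spaces $H^1(X,\fu_E^-(-N_0))$.

The group $\Gm$ acts on $R$ through $\Ad\gamma$, and contracts $R$ onto $Z$ as $t\to\infty$. So the weights of $\cO(R)$ are non-negative, and the ideal $I_Z$ is the part of positive weight.

Let $\delta_Z$ be the D-module direct image of $\cO_Z$ to $R$. It is $\Gm$-equivariant, and its weights are $\le0$ by (D3). It follows that for $c\ge0$,
\begin{equation}\label{eqn-order}
I_Z^{c+1}\text{ kills the part of }\delta_Z\text{ of weights }\ge-c.
\end{equation}

By the first vanishing in (\ref{eqn-far}), the map $\Bun_{P^-}^{N_0}\to\Bun_G^{N_0}$ is smooth along the image of $R$. Let $\Omega$ be the pullback to $R$ of its relative cotangent bundle.
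\begin{itemize}
\item In case (I), the map $R\to Y^0$ is smooth with relative cotangent bundle $\Omega$. It is equivariant for the actions of $\Gm$ through $\Ad\gamma$.
\item In case (II), the stack $R/\Gm=(Z\times\BB\Gm)\times_{\Bun_M}\Bun_{P^-}$ is smooth over $\Bun_G^0$, with relative cotangent bundle $\Omega$.
\end{itemize}
By the inequality in (\ref{eqn-far}), no point of $V_0$ lies over a $G$-torsor coming from $Z$.

\ssec{The phase function}
Since $2g-2+\deg N_0>0$, there is a non-zero $\omega\in H^0(X,\Omega_X(N_0))$. Serre duality identifies $T_z^*Z$ with $H^0(X,\fm_E\otimes\Omega_X(N_0))$. Choose $S\in\cO(Z)$ with
$$dS(z_1)=\dg\otimes\omega.$$
Its pullback to $R$ is $\Gm$-invariant. Its relative differential is an invariant section $\sigma$ of $\Omega$.

\begin{lem}\label{lem-transversal}
After shrinking $Z$ around $z_1$, the section $\sigma$ is transversal, and its zero locus is connected and contains $Z$.
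\end{lem}

\proof
Let $E'$ be a $P^-$-torsor giving a point of $R$ over $z\in Z$, and let $E$ be its $M$-torsor. The relative tangent space at this point is $H^0(X,(\fg/\fp^-)_{E'}(-N_0))$. It maps to $T_zZ$ by the boundary map of the sequence $0\to\fm\to\fg/\fu^-\to\fg/\fp^-\to0$. The dual sequence is $0\to\fu^-\to\fp^-\to\fm\to0$. So, up to sign, $\sigma(E')$ is the image of $dS(z)$ under the boundary map
$$H^0(X,\fm_E\otimes\Omega_X(N_0))\to H^1(X,\fu^-_{E'}\otimes\Omega_X(N_0)).$$
This map is zero when $E'$ is induced from $E$. Hence $\sigma$ vanishes on $Z$.

Deform the induced torsor by a cocycle $1+\varepsilon v$ with values in $\fu^-_E(-N_0)$. The boundary of $dS(z)$ is then represented by $\pm\varepsilon[v,dS(z)]$. Thus the normal derivative of $\sigma$ at $z_1$ is, up to sign, the map on $H^1$ induced by
$$\on{ad}(\dg\otimes\omega):\fu_E^-(-N_0)\to\fu_E^-\otimes\Omega_X(N_0).$$
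On $\fg_{-j}$ this is multiplication by $-j\omega$. Its cokernel is a torsion sheaf, so it is surjective on $H^1$.

Shrink $Z$ so that $\sigma$ is transversal at every point of $Z$. The non-transversal zeros form a closed $\Gm$-stable subset of $R$ that misses $Z$. Such a subset is empty. The zero locus is connected because it is contracted onto $Z$.

\qed[Lemma \ref{lem-transversal}]

\ssec{Proof of Proposition-Construction \ref{prop-charts} in case (I)}
Take $W=R$, $W_\infty=Z$ and $\cN=\delta_Z$. Conditions (a) and (b) follow from Lemma \ref{lem-transversal}.

Both differentials on $\cK^\bullet$ commute with $\Gm$. Let $\cK_1^\bullet$ be the part of weights $\ge-c$. It is a direct summand, so $H^1(\cK_1^\bullet,\sigma\wedge)=0$ by Lemma \ref{lem-kash}(1). By (\ref{eqn-order}), $\cK_1^0$ is killed by $I_Z^{c+1}$. Any given element of $\cK^0$ lies in $\cK_1^0$ for large $c$. This proves (c).

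\qed[Case (I)]

\ssec{Proof of Proposition-Construction \ref{prop-charts} in case (II)}

Here $\Gm$ acts by automorphisms of the underlying $G$-torsors. We use the infinitude of $\Exp_\gamma$ to remove these automorphisms by a slice in $F$.

\sssec{Trivializing the fibration}
Restrict the universal $P^-$-torsor to $N$. This gives a $P_N^-$-torsor on $R/\Gm$ whose $M_N$-torsor is induced from $R\to R/\Gm$ through $\gamma$. The group $U_N^-$ is filtered by vector groups, and coherent sheaves on $R/\Gm$ have no higher cohomology. So the $P_N^-$-torsor is itself induced through $\gamma$. Hence
$$Y^0\times_{\Bun_G}(R/\Gm)\simeq(R\times F)/\Gm,$$
and the twisting on this stack is pulled back from $F/\Gm$.

\sssec{A slice}
By Lemma \ref{lem-exp}(1), there is a point $f\in F$ with
\begin{equation}\label{eqn-f}
\psi_f|_{\fu_N\cap\fk_f}=0,\qquad\dg\notin\fu_N+\fk_f.
\end{equation}
Let $O=U_Nf$. Since $\dg+\fu_N$ is $U_N$-stable, the vector field $\dg$ is nowhere tangent to $O$.

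\begin{lem}\label{lem-slice}
There is a connected smooth affine locally closed subvariety $\Sigma\subset F$, containing $O$ as a closed subvariety, such that the action map $\Gm\times\Sigma\to F$ is \'etale.
\end{lem}

\proof
By Chevalley's theorem, $F$ is an orbit in the projective space of a representation of $G_N$. Consider the homogeneous polynomials of a fixed large degree that vanish on the closed $U_N$-stable set $(\ol F-F)\cup(\ol O-O)$. Their restrictions to $O$ form a non-zero representation of $U_N$. So one of them restricts to a non-zero invariant section on $O$, and such a section vanishes nowhere. The non-vanishing locus $F'\subset\ol F$ of this polynomial is an affine open of $F$ in which $O$ is closed.

As $\dg$ is nowhere tangent to $O$, there is a function $\phi\in\cO(F')$ with $\phi|_O=0$ and $\dg(\phi)|_O=1$. Take for $\Sigma$ the component of $\{\phi=0,\ \dg(\phi)\ne0\}$ that contains $O$.

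\qed[Lemma \ref{lem-slice}]

Put $\wt F:=\Gm\times\Sigma$, and define
$$W:=(R\times\wt F)/\Gm\simeq R\times\Sigma,\qquad W_\infty:=Z\times\Sigma.$$
The variety $W$ is \'etale over $(R\times F)/\Gm$, hence smooth over $Y^0$. The bundle $\Omega^1_{W/Y^0}$ and the relative differential of $S$ are the pullbacks of $\Omega$ and $\sigma$. So condition (a) follows from Lemma \ref{lem-transversal}.

\sssec{The module $\cN$}
Consider the closed subvariety
$$\wt O:=\Gm\times O=Q/(U_N\cap K_f)$$
of $\wt F$. The map $\wt O\to F$ is $Q$-equivariant. By the first condition in (\ref{eqn-f}), the twisting is $Q$-equivariantly trivial on $\wt O$. So $\cO_{\wt O}$ is a $Q$-equivariant twisted D-module.

Let $\cG$ be its direct image to $\wt F$. We use the same letter for the space of global sections. This space is also the space of global sections of the direct image of $\cO_{\wt O}$ to $F$. Hence it is a $(\fg_N,Q)$-module. In particular it is graded, and $\fu_N$ acts on it locally finitely.

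Let $\cN$ be the descent to $W$ of the $\Gm$-equivariant twisted D-module $\delta_Z\boxtimes\cG$. It is non-zero and is supported on $Z\times O$. This gives (b).

\sssec{Finish of the proof}
We have
$$\cK^\bullet=\big(H^0(R,\Lambda^\bullet\Omega\otimes\delta_Z)\otimes\cG\big)^{\Gm}.$$
A given element of $\cK^0$ involves only a finite-dimensional graded subspace $\cG_0\subset\cG$. Put
$$\cG_1:=U(\fg_N)\cG_0=U(\fp_N^-)U(\fu_N)\cG_0.$$
The space $U(\fu_N)\cG_0$ is finite-dimensional, and $\fp_N^-$ does not raise weights. So the weights of $\cG_1$ are bounded above by some $c\ge0$. Define $\cK_1^\bullet$ by replacing $\cG$ with $\cG_1$ in the formula for $\cK^\bullet$.

The operator $\sigma\wedge$ acts on the first tensor factor only. Thus it preserves $\cK_1^\bullet$, and $H^1(\cK_1^\bullet,\sigma\wedge)=0$ by Lemma \ref{lem-kash}(1) applied to $\delta_Z$. Only the weights $\ge-c$ of $\delta_Z$ contribute to $\cK_1^0$. So $I_Z^{c+1}$ kills $\cK_1^0$ by (\ref{eqn-order}).

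It remains to check that $\nabla$ preserves $\cK_1^\bullet$. The complex $(\cK^\bullet,\nabla)$ consists of the $\Gm$-basic forms in the de Rham complex of $\delta_Z\boxtimes\cG$ on $R\times\wt F$ relative to $Y^0$. The latter is the Chevalley complex of the Lie algebroid $T_{R/\Bun_G}$ with coefficients in $\delta_Z\otimes\cG$. A section of this algebroid lifts to a $G_N$-invariant vector field on
$$R\times_{\Bun_G}\Bun_G^N\simeq R\times G_N.$$
It therefore acts on $\delta_Z\otimes\cG$ by an operator $\xi\otimes1+\sum\phi_i\otimes x_i$, where $\xi$ is a vector field on $R$, $\phi_i\in\cO(R)$ and $x_i\in\fg_N$. Such operators preserve $\delta_Z\otimes\cG_1$. This proves (c).

\qed[Proposition-Construction \ref{prop-charts}]

\section{Step 4}\label{sec-4}

This section proves Proposition \ref{prop-trunc}. The main input is a statement about $F$ alone.

\ssec{Finiteness of weights}

\begin{lem}\label{lem-weights}
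Suppose that $\Exp_\gamma$ is finite, and let $\cP$ be a $G_N$-equivariant line bundle on $F$. There is a finite set of integers that contains the $\Gm$-weights of $\Gamma(F/U_N,\cP^{-1}\otimes\cN)$ for all $\cN\in\Dmod_\psi(F/Q)$.
\end{lem}

\proof
Let $\cD$ be the sheaf of twisted differential operators on $F$, and let $\mu:\Lie Q\to\cD$ be the action. On a weakly $Q$-equivariant $\cD$-module, the derivative of the $Q$-action minus $\mu$ is a $\cD$-linear action of $\Lie Q$. We call it the \emph{defect}.

Let $\cA^\bullet=\cD\otimes_\cO\cP\otimes\Lambda^{-\bullet}\fu_N$ be the complex computing the homology of $\fu_N$ acting on $\cD\otimes_\cO\cP$ by the defect. Let $s$ be the defect of $\dg$ on $\cA^\bullet$. The cohomology of $U_N$ agrees with that of its Lie algebra, so
$$\Gamma(F/U_N,\cP^{-1}\otimes\cN)=\RHom_\cD(\cA^\bullet,\cN).$$
The generator of $\Lie\Gm$ acts on the right side by precomposition with $-s$. As $\cA^\bullet$ is bounded, it is enough to show that each cohomology sheaf $\cH$ of $\cA^\bullet$ is killed by a non-zero polynomial in $s$.

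The module $\cH$ is coherent and weakly $Q$-equivariant. The defect of $\fu_N$ on $\cH$ is zero, because a Lie algebra acts trivially on its own homology. In particular $s$ commutes with $Q$ on $\cH$.

Let $k'$ be an algebraic closure of $k(s)$. Suppose that no non-zero polynomial in $s$ kills $\cH$. Then $\cH':=\cH\otimes_{k[s]}k'$ is a non-zero coherent twisted D-module on $F_{k'}$. By Kashiwara's lemma on a smooth open part of its support, and by generic freeness, it has a non-zero derived fiber at some $f\in F(k')$.

The stabilizer $Q_f$ acts algebraically on the cohomology of this fiber. An element $y\in\Lie Q_f$ with image $a\in k'=\Lie\Gm$ acts there by the scalar $\pm\psi_f(y)+as$, where the sign depends only on conventions. The elements of $\fu_N\cap\fk_f$ act locally nilpotently, so $\psi_f$ vanishes on them.

The set $\Exp_\gamma$ is the image of a morphism from a $k$-variety to $\mathbb A^1$. Being finite, it does not change when $k$ is replaced by $k'$. By Lemma \ref{lem-exp}(1) over $k'$, there is $y\in\dg+\fu_N$ that stabilizes $f$, and $\psi_f(y)\in\Exp_\gamma\subset k$. The element $y$ is conjugate to $\dg$, so it is the derivative of a cocharacter of $Q_f$ and acts with integer eigenvalues. Hence $\pm\psi_f(y)+s\in\mathbb Z$. This is impossible, since $s$ is transcendental over $k$.

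\qed[Lemma \ref{lem-weights}]

\ssec{Proof of Proposition \ref{prop-trunc}}

Write $V=V_n$, and choose a cocharacter $\gamma$ that defines the parabolic $P$ and the Levi subgroup $M$ of the stratum.

\sssec{Reduction to a vanishing statement}
By the adjoint functor theorem, it suffices to show that $i_*$ preserves limits. The variety $F$ has an ample equivariant line bundle. So $\QCoh(V^K)$ is generated by the objects $\cE\otimes\cP$, where $\cE$ is a perfect complex on $V$ and $\cP$ is an equivariant line bundle on $F$. By (D1), it suffices to show that each functor
$$\cN\mapsto\RHom(\ind(\cE\otimes\cP),i_*\cN)$$
preserves limits. By (D2) and (D3), this functor has an exhaustive filtration with graded pieces
$$\Phi_l(\cN)=\Gamma(\mathcal Z^K,\cE_l\otimes\cP^{-1}\otimes\cN),\qquad\cE_l:=\cE^\vee|_{\mathcal Z}\otimes\det\Nor\otimes\Sym^l\Nor.$$
Here $\Nor$ is the normal bundle of $\mathcal Z$ in $V$. Each $\Phi_l$ is corepresentable by (D1), so it preserves limits. We are reduced to the following.

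\begin{goal}
The functor $\Phi_l$ is zero for large $l$.
\end{goal}

\sssec{The geometry of the stratum}
Choose a smooth surjection $Z\to\mathcal Z_M$ from an affine scheme, together with a trivialization of the $M$-torsor along $N\times Z$. Let $H$ be the group scheme over $Z$ with fibers $H^0(X,U_E)$.

By (\ref{eqn-vanish}), $H$ is smooth and unipotent, and the restriction map $H\to U_N\times Z$ is surjective, with smooth unipotent kernel $H'$. For the same reason, every $P$-torsor lifting $E$ is induced from $E$, locally on the base. Hence the base change of $\mathcal Z^K\to\mathcal Z$ along $Z\times\BB\Gm\to\mathcal Z_M$ is the left column of a Cartesian square
$$
\begin{array}{ccc}
(Z\times F)/(\Gm\ltimes H)&\longrightarrow&Z\times F/Q\\
\downarrow&&\downarrow\\
Z/(\Gm\ltimes H)&\longrightarrow&Z\times\BB Q.
\end{array}
$$
The rows are gerbes for $H'$. By (D4), the pullback of $\cN$ to the upper left corner comes from an object $\cN'\in\Dmod_\psi(Z\times F/Q)$.

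\sssec{Finish of the proof}
The fibers of $\Nor$ over $Z$ are the spaces $H^1(X,\fu_E^-)$, whose weights are $\le-1$. So the weights of $\cE_l$ are $\le c_1-l$, for a constant $c_1$.

Let $\cE'_l$ be the direct image of $\cE_l$ along the lower row. It is computed by the Chevalley complex of $\Lie H'$, and $(\Lie H')^*$ has negative weights. So $\cE'_l$ is a bounded coherent complex with weights $\le c_1-l$. As $Z$ is smooth and affine and $U_N$ is unipotent, $\cE_l'$ lies in the thick subcategory generated by the twists of $\cO_Z$ by characters of weight $\le c_1-l$.

Now push $\cE_l\otimes\cP^{-1}\otimes\cN$ forward to $\mathcal Z_M$ as a quasi-coherent complex. Its pullback to $Z$ is the graded complex
$$\Gamma(Z\times F/U_N,\ \cE'_l\otimes\cP^{-1}\otimes\cN').$$
Taking $\cO$-module sections of $\cN'$ along $Z$ gives an object of $\Dmod_\psi(F/Q)$. So by Lemma \ref{lem-weights}, the displayed complex has weights $\le c_1+c_2-l$, where $c_2$ does not depend on $\cN$ or $l$.

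For $l>c_1+c_2$, the direct image on $\mathcal Z_M$ therefore has no component of weight $0$ for the central automorphisms $\gamma(\Gm)$. Its global sections, which are $\Phi_l(\cN)$, vanish.

\qed[Proposition \ref{prop-trunc}]

\appendix

\section{Exponents}\label{app-exp}
\setcounter{subsection}{1}

Fix $\gamma$. Call $f\in F$ \emph{relevant} if $\psi_f$ vanishes on $\fu_N\cap\fk_f$.

\begin{lem}\label{lem-exp}\hfill
\begin{itemize}
\item[(1)] The set $\Exp_\gamma$ is finite if and only if $\dg\in\fu_N+\fk_f$ for every relevant $f$. In that case it consists of the numbers $\psi_f(y)$, with $f$ relevant and $y\in\fk_f\cap(\dg+\fu_N)$.
\item[(2)] Let $G$ be semisimple. If some $\Exp_\gamma$ is infinite, then this happens for a $\gamma$ in the coroot lattice that defines a maximal proper parabolic.
\end{itemize}
\end{lem}

\proof
A form $\xi$ with $\xi|_{\fu_N}=0$ and $\xi|_{\fk_f}=\psi_f$ exists exactly when $f$ is relevant. If $f$ is relevant and $\dg\notin\fu_N+\fk_f$, then $\langle\xi,\dg\rangle$ can be any element of $k$.

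If instead there is $y\in\fk_f\cap(\dg+\fu_N)$, then $\langle\xi,\dg\rangle=\psi_f(y)$. Write $y=\Ad(v)\dg$ with $v\in U_N$. The point $f'=v^{-1}f$ is fixed by $\gamma$, and $\psi_f(y)=\psi_{f'}(\dg)$. The tangent spaces of the fixed locus $F^\gamma$ are spanned by $\fm_N$, so $F^\gamma$ is a finite union of $M_N$-orbits. The function $f'\mapsto\psi_{f'}(\dg)$ is constant on each orbit. This proves (1).

For (2), conjugate $\gamma$ into the dominant chamber. Write $\gamma=\sum n_i\gamma_i$ with rational $n_i>0$, where the $\gamma_i$ are positive multiples of fundamental coweights that lie in the coroot lattice. The nilradical attached to $\gamma$ contains the one attached to each $\gamma_i$. Hence $\Exp_\gamma\subset\sum n_i\Exp_{\gamma_i}$, and some $\Exp_{\gamma_i}$ is infinite.

\qed[Lemma \ref{lem-exp}]

\sssec{Verification of Example \ref{exam-wild}}\label{sssec-wild}
We may take $\gamma$ in $T$. Consider polar parts with regular semisimple leading coefficients. If such a polar part lies in a parabolic subalgebra containing $\ft$, then it can be conjugated into $\ft$, order by order, by the corresponding parabolic subgroup. Two such $\ft$-valued polar parts are $G_N$-conjugate only if they are conjugate under the Weyl group at each point of $N$.

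It follows that every $\xi$ in the definition of $\Exp_\gamma$ is $G_N$-conjugate to $\psi=(\psi_x)_{x\in N}$, and hence $P_N$-conjugate to $(w_x\psi_x)_x$ for some elements $w_x$ of the Weyl group. Conjugation by $P_N$ does not change $\langle\xi,\dg\rangle$, because $\xi$ kills $\fu_N$. So $\Exp_\gamma$ is finite.

\sssec{Proof of Proposition \ref{prop-parahoric}}
Let $\ol G$ and $\ol T$ be the products of copies of $G$ and of $T$ indexed by the points of $N$. We have $G_N=\ol G\ltimes G_N^+$ with $G_N^+$ unipotent.

Suppose that $K$ is parabolic. By the Bruhat decomposition, each $P_N$-orbit on $F$ contains a $\gamma$-fixed point. Hence $\fk_f$ meets $\dg+\fu_N$ for every $f$, and Lemma \ref{lem-exp}(1) applies.

Conversely, suppose that there are finitely many exponents. Since $\psi=0$, all points are relevant. By the proof of Lemma \ref{lem-exp}, every $f\in F$ is then a $U_N$-translate of a $\gamma$-fixed point. So $\lim_{t\to0}\gamma(t)f$ exists in $F$. The same holds for all $G_N$-conjugates of $\gamma$, and in particular for the cocharacters $(w_x\gamma)_x$ of $\ol T$, where $\gamma$ runs over the cocharacters of $T$.

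This family of cocharacters is stable under inversion. It generates $\ol T$, because $G$ is semisimple. Taking successive limits, we find a $\ol T$-fixed point in $F$. So we may assume that $\ol T\subset K$.

Let $\ol K$ be the image of $K$ in $\ol G$. The above limits also exist in $\ol G/\ol K$. A map from $\mathbb P^1$ to an affine variety is constant. Therefore:
\begin{itemize}
\item[($*$)] $\ol T$ acts trivially on every closed affine $\ol T$-stable subvariety of $F$ or of $\ol G/\ol K$.
\end{itemize}

Let $\alpha$ be a root of $\ol G$, and let $L_\alpha$ be the centralizer of the torus $(\ker\alpha)^0$. The $L_\alpha$-orbit of the base point of $\ol G/\ol K$ is a component of the fixed locus of this torus, so it is closed. If neither $\alpha$ nor $-\alpha$ were a root of $\ol K$, the stabilizer in $L_\alpha$ would have identity component $\ol T$. The orbit would then be affine with a non-trivial $\ol T$-action, contrary to ($*$). By \cite[Ch.~VI, \S1.7, Proposition 20]{Bou}, $\ol K$ is parabolic.

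The fiber of $F\to\ol G/\ol K$ over the base point is a $G_N^+$-orbit, so it is affine. By ($*$), $\fk$ contains all non-zero weight spaces of $\Lie G_N^+$. Let $\alpha$ be a root of $\ol K$, and let $z$ be a coordinate at the corresponding point of $N$. Then $\fk$ contains the root vector $e_\alpha$, and hence the elements $[e_\alpha,z^je_{-\alpha}]$ for $j\ge1$. As $\ol K$ is parabolic and $G$ is semisimple, these elements span the zero weight space of $\Lie G_N^+$. So $K$ contains $G_N^+$ and is parabolic.

\qed[Proposition \ref{prop-parahoric}]

\section{The very good property}\label{app-good}
\setcounter{subsection}{1}

For $N_0=0$ the next lemma is due to Beilinson and Drinfeld \cite[Proposition 2.1.2]{BD}, and we adapt their method. See \cite{Soi} for a related result on parabolic vector bundles.

\begin{lem}\label{lem-codim}
Let $N_0$ be an effective divisor with $2g-2+\deg N_0>0$. Let $G$ be reductive, and semisimple if $N_0=0$. For $n>0$, the locus in $\Bun_G$ where $\dim H^0(X,\fg_E(-N_0))\ge n$ has codimension $>n$.
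\end{lem}

\proof
It suffices to show that the stack of pairs $(E,v)$ with $0\ne v\in H^0(X,\fg_E(-N_0))$ has dimension less than $\dim\Bun_G=(g-1)\dim G$.

First suppose that $v$ lies generically in the orbit $\mathbb O$ of a nilpotent element $e\neq0$. In this proof $\fg=\bigoplus\fg_i$ denotes the Jacobson--Morozov grading of $e$, and $P_e$ is the parabolic with Lie algebra $\fg_{\ge0}$. The section $v$ determines a generic reduction of $E$ to $P_e$. It extends to a reduction $E'$ over $X$. Then $v$ is a section of $(\fg_{\ge2})_{E'}(-N_0)$ that lies generically in the open $P_e$-orbit.

The deformations of $(E',v)$ are governed by the two-term complex
$$\on{ad}v:(\fg_{\ge0})_{E'}\to(\fg_{\ge2})_{E'}(-N_0).$$
This map is generically surjective, so there are no obstructions. The stack of pairs $(E',v)$ is thus smooth, of dimension
$$(g-1)(\dim\fg_0+\dim\fg_1)-\deg(\fg_1)_{E'}-\deg N_0\cdot\dim\fg_{\ge2}.$$
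Here $P_e$ acts on $\fg_i$ through its Levi quotient.

The map $\on{ad}v:(\fg_{-1})_{E'}\to(\fg_1)_{E'}(-N_0)$ is generically bijective, and $\fg_{-1}$ is dual to $\fg_1$. Hence $2\deg(\fg_1)_{E'}\ge\deg N_0\cdot\dim\fg_1$. Also,
$$\dim\mathbb O=\dim G-\dim\fg_0-\dim\fg_1=\dim\fg_1+2\dim\fg_{\ge2}.$$
So the dimension of our stack is at most
$$(g-1)\dim G-\tfrac12(2g-2+\deg N_0)\dim\mathbb O\ <\ \dim\Bun_G.$$

The invariant polynomials of any section $v$ are constant on $X$. If $N_0\ne0$ they vanish, so $v$ is nilpotent and we are done.

Let $N_0=0$, so that $g\ge2$, and let $v$ be non-nilpotent. Its semisimple part reduces $E$ to a proper Levi subgroup $L$. Then $v$ is the sum of a constant element of $\Lie Z_L$ and a nilpotent section for $L$. By the nilpotent case for $L$, such pairs form a family of dimension at most $\dim Z_L+(g-1)\dim L$. This is less than $(g-1)\dim G$, because $\dim G-\dim L\ge2\dim Z_L>0$.

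\qed[Lemma \ref{lem-codim}]

\sssec{Proof of Lemma \ref{lem-good}}
The map $Y^0\to\Bun_G$ is smooth. In both cases, the Lie algebra of automorphisms of a point of $Y^0$ over $E$ is contained in $H^0(X,\fg_E(-N_0))$. So the claim follows from Lemma \ref{lem-codim}.

\qed[Lemma \ref{lem-good}]

\end{document}
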